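# Distinct Elements with Deletions: Tight Lower Bounds and a Space-Optimal Sketch

Claude

*Autonomous unpublished manuscript*

**Abstract.** An *$L_0$ sketch* processes $m$ additive updates to a vector in $\mathbb Z^n$ and estimates the number of non-zero entries within a factor $1\pm\varepsilon$, with failure probability $\delta$. This is the distinct elements problem with deletions.

Without deletions, the optimal space is known in all parameters. With deletions, two gaps have remained. The sketch of Kane, Nelson and Woodruff (2010) spends $\log(1/\varepsilon)$ bits per counter that no lower bound accounts for. Moreover, the factors $\log(1/\delta)$ and $\log\log m$ were only known to be necessary separately.

We close the first gap with a smaller sketch and the second with a stronger lower bound. For $n^2\le m\le n^{O(1)}$, polynomially bounded updates, sufficiently small $\varepsilon$ and $\varepsilon^{-2}\log(1/\delta)\le n^{0.99}$, the optimal space is
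$$\Theta\big(\varepsilon^{-2}\log(1/\delta)\,\log n\,\log\log n\big)\text{ bits.}$$
For constant $\delta$ we obtain tight bounds all the way down to $\varepsilon=1/n$.

## 1 Introduction

**Table 1.** Space in bits for counting distinct elements, in the parameter range of the abstract. Side conditions of the earlier lower bounds are omitted.

| Updates | Bound | Source |
|---|---|---|
| insertions only | $\Theta(\varepsilon^{-2}\log\frac1\delta+\log n)$ | [1, 2, 9, 12] |
| with deletions | $O(\varepsilon^{-2}\log\frac1\delta\,\log n\,(\log\frac1\varepsilon+\log\log n))$ | [12] |
| with deletions | $\Omega(\varepsilon^{-2}\log\frac1\delta\,\log n)$ | [9] |
| with deletions | $\Omega(\varepsilon^{-2}\log n\,\log\log n)$ | [16] |
| with deletions | $\Theta(\varepsilon^{-2}\log\frac1\delta\,\log n\,\log\log n)$ | **new** |

A *turnstile stream* starts from $x=0\in\mathbb Z^n$ and applies at most $m$ updates $x_i\leftarrow x_i+\Delta$ with integers $|\Delta|\le M$. It is *strict* if no entry ever becomes negative. An *$(\varepsilon,\delta)$-algorithm* reads the stream once and estimates $\|x\|_0=|\{i:x_i\ne0\}|$. On every fixed stream, its error must be at most $\varepsilon\|x\|_0$ with probability at least $1-\delta$. Throughout, $\delta\le1/3$ and $\log$ has base 2.

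Table 1 lists the best earlier bounds known to us. For insertions only, attention has moved on to leading constants [10, 14]. With deletions, the known bounds meet when $\delta$ is constant and $1/\varepsilon$ is polylogarithmic [16]. We determine the space well beyond that case. In the next two statements, $\varepsilon\le2^{-12}$, $m\ge n^2$ and $1\le M\le m^{O(1)}$.

**Theorem 1** (summary of Theorems 5 and 9). *If $\varepsilon^2n\ge1$ and $\log(1/\delta)=O((\varepsilon^2n)^{0.99})$, the optimal space is*
$$\Theta\big(\varepsilon^{-2}\log(1/\delta)\,\log(2\varepsilon^2n)\,\log\log m\big),$$
*for strict and for general turnstile streams.*

A second regime begins when the slack $\varepsilon n$ drops below the standard deviation $\Theta(\sqrt n)$ of a random count.

**Theorem 2** (summary of Theorems 4, 5 and 9). *If $1/n\le\varepsilon\le1/\sqrt n$ and $\delta$ is constant, the optimal space for general turnstile streams is*
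$$\Theta\big(n\log\log m+n\log\tfrac1{\varepsilon^2n}\big).$$

**Lower bounds: compatible inputs and tilting.** One step of our proofs parallels the method that Groot Koerkamp, Hermann, Sanders and Walzer [7] use for $k$-perfect hashing. They bound the number of inputs that one stored object can be *compatible* with. To evaluate the resulting probability, they tilt independent bounded variables until the required total is their mean. What remains is an explicit exponential term and a local limit factor. We use the same computation to show that a random query separates two distant inputs with probability well above $\delta$. All inputs compatible with one set of answers are then close together.

Counting suffices for the term $n\log\frac1{\varepsilon^2n}$. For the factor $\log\log m$ we also split the input into many summands, following Woodruff and Yang [16]. We then test only half of the coordinates. The untested half masks anything the algorithm stores about many coordinates jointly, so a typical tested coordinate has to pay for itself.

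**Upper bound: audited bins.** A counter modulo a small prime overlooks entries divisible by that prime. The sketch of [12] makes this bias smaller than $\varepsilon$ by using a large prime everywhere. We keep cheap, biased counters and measure their bias by auditing a few random bins with better counters. These are audited in turn by still fewer and still better ones. Both the space and the variance form geometric series.

## 2 Tight Lower Bounds for $L_0$ Estimation

Section 2.1 carries out the tilting computation. Section 2.2 combines it with a counting argument, and Section 2.3 proves the main lower bound.

An algorithm with space $s$ has at most $2^s$ memory states between updates. It may read a random tape $\omega$ and its position in the stream for free. Our streams use only $\Delta\in\{-1,0,1\}$, with zeros serving as padding. By taking the median of $O(1)$ copies, we may assume $\delta\le e^{-28}$.

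### 2.1 Tilting Gives the Probability of Separation

A *$\theta$-step* is a random variable that equals $+1$ and $-1$ with probability $\theta$ each, and $0$ otherwise.

**Lemma 3.** *Let $W$ be a sum of $d$ independent $\theta$-steps, where $\theta\le1/4$ and $v:=\theta d\ge16$. For all $c\in\mathbb R$ and $0\le\tau\le v/2$,*
$$\Pr[|c+W|>\tau]\ge\exp(-11-2\tau^2/v).$$

Exponential tilting is classical, and we follow its use in [7, Section 2.2]. Our local limit factor has to be uniform in $\theta$. We obtain it from Darroch's theorem [3]: *if a sum of independent Bernoulli variables has an integer mean, then that mean is a most likely value.*

*Proof.* Fix an integer $0\le t\le v$. For a $\theta$-step $\xi$ and $\lambda=e^u$ with $u\in[0,1]$, define
$$\Pr[\tilde\xi=i]=\zeta\lambda^i\Pr[\xi=i],\qquad \zeta^{-1}=1+2\theta(\cosh u-1)\in[1,2].$$
Then $\mathbb E\tilde\xi=2\theta\zeta\sinh u\ge\theta u$ and $\operatorname{Var}\tilde\xi\le2\theta\cosh u\le4\theta$. By continuity, some $u\le t/v$ gives $\mathbb E\tilde\xi=t/d$.

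Let $\tilde W$ be a sum of $d$ independent copies of $\tilde\xi$. Every outcome with total $t$ is reweighted by the same factor, so
$$\Pr[W=t]=\zeta^{-d}\lambda^{-t}\Pr[\tilde W=t]\ge e^{-t^2/v}\Pr[\tilde W=t].\tag{1}$$

The generating function of $\tilde\xi+1$ is proportional to $\theta+(1-2\theta)\lambda z+\theta\lambda^2z^2$. Its roots are real and negative because $\theta\le1/4$. Hence $\tilde\xi+1$ is a sum of two independent Bernoulli variables, and $t$ is a most likely value of $\tilde W$. By Chebyshev's inequality, $\tilde W$ lies within $4\sqrt v$ of $t$ with probability at least $3/4$. This range contains at most $9\sqrt v$ integers, so $\Pr[\tilde W=t]\ge1/(12\sqrt v)$.

Now sum (1) over the integers in $(\tau,\tau+2\sqrt v]$. There are at least $\sqrt v$ of them, and each satisfies $t\le v$ and $t^2/v\le2\tau^2/v+8$. This gives the claimed bound for $\Pr[W>\tau]$. As $W$ is symmetric, $\Pr[|c+W|>\tau]\ge\Pr[W>\tau]$. ∎

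### 2.2 A State Is Compatible with Few Inputs

**Theorem 4.** *Let $\varepsilon\ge1/n$, $\varepsilon^2n\le1/256$ and $m\ge n^2$. Every $(\varepsilon,\delta)$-algorithm for general turnstile streams needs $\Omega(n\log\frac1{\varepsilon^2n})$ bits.*

Green-Maimon and Zamir [6] found a low-error regime of the same form for the second frequency moment.

*Proof.* Let $L=\lfloor1/(64\varepsilon^2n)\rfloor\ge4$. The stream adds a uniformly random $x\in[L]^n$, padded to exactly $nL$ updates. It then subtracts a query $y\in[L]^n$. Its length is at most $2nL\le m$. The tape and the state after the first part determine the output $f(y)$ for every $y$.

Call $x$ *compatible* with $f$ if $|f(y)-\|x-y\|_0|\le\varepsilon n$ for all but a $10\delta$ fraction of the queries. By Markov's inequality, the true input is compatible with probability at least $0.9$. Fix a tape for which this holds.

Suppose $x$ and $x'$ differ in $d\ge n/4$ positions. For uniform $y$, the difference $\|x-y\|_0-\|x'-y\|_0$ is a sum of $d$ independent $(1/L)$-steps. We apply Lemma 3 with $\tau=2\varepsilon n$ and $v=d/L\ge16(\varepsilon n)^2$. The difference exceeds $2\varepsilon n$ in absolute value with probability at least $e^{-12}>20\delta$. So $x$ and $x'$ cannot be compatible with the same $f$.

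Each state is therefore compatible with at most $2^nL^{n/4}$ inputs. From $2^s\cdot2^nL^{n/4}\ge0.9L^n$ we get $s\ge\frac n4\log L-1$. ∎

### 2.3 The Three Logarithmic Factors Multiply

**Theorem 5.** *Let $1/n\le\varepsilon\le2^{-12}$ and $\kappa=\min\{n,\varepsilon^{-2}\log(1/\delta)\}$, and let $m/n$ exceed a sufficiently large constant. Every $(\varepsilon,\delta)$-algorithm needs*
$$\Omega\big(\kappa\,\log(2n/\kappa)\,\log\log(m/n)\big)$$
*bits, even for strict turnstile streams with $M=1$.*

**Choosing parameters.** Let $L$ be the largest integer with $2nKL\le m$, where
$$Q=L!\qquad\text{and}\qquad K=(100LQ)^2.$$
Then $L\ge16$ and $\log L=\Omega(\log\log(m/n))$. Let $k$ be the largest multiple of 40 with
$$k\le\min\Big\{n,\ \frac{\ln(1/\delta)}{10240\,\varepsilon^2}\Big\}.$$
Then $k\ge4000$ and $k=\Theta(\kappa)$. Finally, let $\Lambda=\lfloor\log(n/k+1)\rfloor$. It suffices to show $s\ge\frac1{16}k\Lambda\log L$.

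**The hard stream.** For each *level* $\ell\in\{0,\dots,\Lambda-1\}$ and each $i\in[k]$, reserve a *block* $(\ell,i)$ of $2^\ell$ coordinates. The blocks are disjoint, and the coordinates of a block all receive the same updates.

The stream begins with $K$ rounds. Round $j$ adds $a_j(\ell,i)$ to block $(\ell,i)$, where all these numbers are independent and uniform in $[L]=\{1,\dots,L\}$. Each round is padded to exactly $nL$ updates. Let $\sigma_j$ be the state after round $j$, let $\sigma=(\sigma_1,\dots,\sigma_K)$, and let $x(\ell,i)=\sum_ja_j(\ell,i)$. Note that $x(\ell,i)\ge K>Q$.

The proof has three ingredients. The first says that a correct algorithm can tell $x(\ell,i)$ from $x(\ell,i)-Q$ for most $i$. It is a reconstruction from noisy subset sums, in the spirit of Dinur and Nissim [4]. Blocks of geometrically growing size are used in [9, 11].

**Lemma 6.** *Fix a level $\ell$ and a set $T\subseteq[k]$ of size $k/2$. Let $Z$ be an independent, uniformly random subset of $T$, and put*
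$$y_i=\begin{cases}x(\ell,i)&i\in Z,\\ x(\ell,i)-Q&i\in T\setminus Z.\end{cases}$$
*Given $\omega$, $\sigma_K$, $y$ and the values of $x$ on the levels above $\ell$, one can compute $\hat Z\subseteq T$ with $\mathbb E|\hat Z\triangle Z|\le0.2|T|$.*

The second ingredient says that a small algorithm learns little about a typical block. For $S\subseteq[k]$, let $V(\ell,S)$ consist of $\omega$, $\sigma$, and the increments of all rounds on the levels above $\ell$ and on the blocks $\{\ell\}\times S$. For $i\notin S$, define the *deficit*
$$D(\ell,i,S)=\frac1K\sum_{j=1}^K\Big(\log L-H\big(a_j(\ell,i)\mid V(\ell,S)\big)\Big)\ge0.$$

**Lemma 7.** *The variables $a_1(\ell,i),\dots,a_K(\ell,i)$ are independent given $V(\ell,S)$. Moreover, there are a level $\ell$ and a set $T$ of size $k/2$ with*
$$\frac1{|T|}\sum_{i\in T}D(\ell,i,T\setminus\{i\})\le\frac{2s}{k\Lambda}.$$

The third ingredient says that a small deficit hides a shift by $Q$.

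**Lemma 8.** *Let $b_1,\dots,b_K\in[L]$ be independent with $\frac1K\sum_j(\log L-H(b_j))\le\frac14\log L$. Then $\sum_jb_j$ and $\sum_jb_j-Q$ have total variation distance at most $0.03$.*

*Proof of Theorem 5.* Take $\ell$ and $T$ from Lemma 7 and run the decoder of Lemma 6. Fix $i\in T$ and write $V_i=V(\ell,T\setminus\{i\})$ and $D_i=D(\ell,i,T\setminus\{i\})$.

Condition on $V_i$ and on $Z\setminus\{i\}$. This fixes every input of the decoder except $y_i$. The event $i\in Z$ still has probability $1/2$ and is independent of $x(\ell,i)$.

By Markov's inequality, the conditional distributions of the $a_j(\ell,i)$ satisfy the assumption of Lemma 8 with probability at least $1-4D_i/\log L$. When they do, the decoder is wrong about $i$ with probability at least $(1-0.03)/2=0.485$. Averaging over $i\in T$ gives
$$0.2\ \ge\ 0.485\Big(1-\frac{8s}{k\Lambda\log L}\Big),$$
and hence $s\ge\frac1{16}k\Lambda\log L$. ∎

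*Proof of Lemma 6.* For a query $P\subseteq T$, continue the stream as follows. Subtract $x$ on all levels above $\ell$, and subtract $y_i$ from block $(\ell,i)$ for each $i\in P$. The whole stream is strict and has length at most $2nKL\le m$. It does not depend on $\omega$.

On level $\ell$, exactly the blocks in $P\cap Z$ become zero. All lower blocks stay non-zero. The final number of non-zero entries is thus
$$k(2^{\ell+1}-1)-2^\ell|P\cap Z|\ \le\ 2k\cdot2^\ell.$$
The decoder can simulate this continuation for every $P$. Solving for $|P\cap Z|$ gives a number $f(P)$, which is within $2\varepsilon k$ of $|P\cap Z|$ whenever the algorithm is correct.

Call $Z'\subseteq T$ *compatible* with $f$ if $\big|f(P)-|P\cap Z'|\big|\le2\varepsilon k$ for all but a $10\delta$ fraction of the sets $P$. By Markov's inequality, $Z$ is compatible with probability at least $0.9$. The decoder returns the first compatible set, or $\emptyset$ if there is none.

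Suppose $|Z\triangle Z'|\ge k/20$. Form $k/40$ disjoint pairs in $Z\triangle Z'$. Let $P$ be uniform, and condition on its intersection with the rest of $T$. Each paired element contributes a fair bit, up to an additive constant, to $|P\cap Z|-|P\cap Z'|$. This difference is therefore a constant plus $k/40$ independent $\frac14$-steps.

We apply Lemma 3 with $v=k/160$ and $\tau=4\varepsilon k\le v/2$. The difference exceeds $4\varepsilon k$ in absolute value with probability at least
$$\exp(-11-5120\,\varepsilon^2k)\ \ge\ e^{-11}\sqrt\delta\ \ge\ e^3\delta\ >\ 20\delta.$$
So $Z$ and $Z'$ are not both compatible. Whenever $Z$ is compatible, the decoder thus makes fewer than $k/20=0.1|T|$ errors. Otherwise it makes at most $|T|$ errors, and the claim follows. ∎

*Proof of Lemma 7.* The state $\sigma_j$ is a function of $\omega$, $\sigma_{j-1}$ and $a_j$. For fixed $\omega$, the inputs $(a_1,\dots,a_K)$ that produce a given $\sigma$ therefore form a product set. Hence the rounds are independent given $(\omega,\sigma)$, and they remain so when we reveal some entries of each round. This is the first claim. Since $a_j$ is independent of $(\omega,\sigma_{j-1})$, we also get
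$$H(a_j\mid\omega,\sigma)=H(a_j\mid\omega,\sigma_{j-1},\sigma_j)\ge k\Lambda\log L-s.\tag{2}$$

Let $\pi$ be a uniformly random permutation of $[k]$ and put
$$\bar D_r=\mathbb E_\pi\sum_\ell D\big(\ell,\pi(r),\{\pi(1),\dots,\pi(r-1)\}\big).$$
Expand (2) by the chain rule, going through the levels from the top and through each level in the order $\pi$. By conditional independence, revealing entries of other rounds changes none of the terms. Averaging over $j$ and $\pi$ gives $\sum_{r=1}^k\bar D_r\le s$.

Conditioning does not increase entropy, so $D(\ell,i,S)$ is non-decreasing in $S$. By the symmetry of $\pi$, this implies $0\le\bar D_1\le\dots\le\bar D_k$. Hence $\bar D_{k/2}\le2s/k$. The element $\pi(k/2)$ is uniform in $T=\{\pi(1),\dots,\pi(k/2)\}$, so some choice of $\ell$ and $T$ satisfies the second claim. ∎

Lemma 8 is an elementary smoothing estimate, which we prove in Appendix A.

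## 3 Extending Modular Counters to a Space-Optimal Sketch

Let $N=\|x\|_0$, $U=\max\{mM,4\}$ and $\beta=\log\log U$. In this section, all stored random choices count towards the space.

**Theorem 9.** *For $1/n\le\varepsilon\le1/2$ there is an $(\varepsilon,\delta)$-algorithm for general turnstile streams that uses*
$$\begin{array}{ll}O\big(\varepsilon^{-2}\log(1/\delta)\,\log(2\varepsilon^2n)\,\beta\big)\text{ bits}&\text{if }\varepsilon^2n\ge1,\\[3pt] O\big(n\log(1/\delta)\,(\beta+\log\tfrac1{\varepsilon^2n})\big)\text{ bits}&\text{if }\varepsilon^2n<1.\end{array}$$

By taking the median of $O(\log(1/\delta))$ copies, we only need to treat $\delta=1/3$.

### 3.1 The Sketch of Kane, Nelson and Woodruff

The sketch of [12] samples coordinates at geometrically decreasing rates and hashes each sample into $\Theta(\varepsilon^{-2})$ bins. A rough estimate of $N$ selects the rate. Each bin holds a linear combination of its entries modulo a random prime. Only an $O(\varepsilon)$ fraction of the non-empty bins may appear empty, which leads to primes of $O(\log(1/\varepsilon)+\beta)$ bits. Wang [15] shows that small fields suffice when the entries themselves lie in the field. Over the integers, the multiples of the prime remain an obstacle.

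We reuse two components of [12] in the following form.

**Load counters.** Let $b$ be the smallest power of two with $b\ge\log U$. A non-zero entry has at most $b$ prime factors. A *load counter of capacity $t$*, for $t$ a power of two, consists of three independent tables. Each table has a pairwise independent hash function $g:[n]\to[t]$ and a prime $p$ chosen uniformly from the first $tb$ primes. For a vector $v$, it stores the $t$ residues
$$\sum_{i:\,g(i)=r}v_i\bmod p,\qquad r\in[t].$$
These are linear in $v$ and can be maintained under updates. The counter reports the largest number $A$ of non-zero residues in any of its tables. It takes $O(t(\log t+\beta))$ bits, apart from the hash functions.

**Lemma 10.** *Let $v$ have entries of absolute value at most $U$, and let $X=\|v\|_0$. Then $0\le A\le X$ and $\Pr[A\ne X]\le X^6/t^3$. In particular, $\mathbb E(A-X)^2\le X^8/t^3$.*

*Proof.* No table has more than $X$ non-zero residues. It has exactly $X$ unless two non-zero entries collide or $p$ divides one of them. This happens with probability at most $(\binom X2+X)/t\le X^2/t$, independently in the three tables. ∎

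**Rough estimate.** A *scale* is a power of four in $[1,4n)$. The next lemma is standard, and Appendix B contains a proof.

**Lemma 11.** *There is a sketch of $O(\beta\log n)$ bits that always reports "zero" if $N=0$. If $N>0$, then with probability at least $15/16$ it returns a scale $R$ with $N\le R\le2^{15}N$.*

### 3.2 Audited Bins

Consider $B=4^J$ bins with loads $X_1,\dots,X_B$. For each bin $c$, suppose we have a choice of increasingly accurate estimates $A_0(c),\dots,A_J(c)$ of its load. We maintain $A_0(c)$ for all bins.

For each *stage* $j\in[J]$, split the bins into groups of size $4^j$. Before the stream starts, pick one bin from each group uniformly at random. These picks are independent of each other and of the estimates. Let $I_j$ be the set picked at stage $j$. For $c\in I_j$ we maintain both $A_{j-1}(c)$ and $A_j(c)$. The *audited total* is
$$Y=\sum_{c=1}^BA_0(c)+\sum_{j=1}^J4^j\sum_{c\in I_j}\big(A_j(c)-A_{j-1}(c)\big).$$

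This telescoping sum is the multilevel Monte Carlo estimator of Heinrich [8] and Giles [5]. It plays a role similar to bumping in [7], where a small and generous fallback repairs a tight main structure. Here we cannot know in advance which bins will need repair, so we sample them.

**Lemma 12.** *Suppose $\mathbb E(A_j(c)-X_c)^2\le e_c8^{-j}$ for all $j$ and $c$. The estimates may be arbitrarily dependent. Then*
$$\mathbb E\Big(Y-\sum_cX_c\Big)^2\le19\sum_ce_c.$$

*Proof.* Condition on all estimates, including those that are not maintained. Then $Y$ has mean $\sum_cA_J(c)$. As the picks are independent, its variance is at most
$$\sum_{j=1}^J4^j\sum_c\big(A_j(c)-A_{j-1}(c)\big)^2.$$
Each square has expectation at most $2e_c(8^{-j}+8^{1-j})=18e_c8^{-j}$. The expected conditional variance is therefore at most $18\sum_ce_c$. For the conditional mean, Cauchy–Schwarz gives
$$\mathbb E\Big(\sum_c(A_J(c)-X_c)\Big)^2\le B\,8^{-J}\sum_ce_c\le\sum_ce_c.$$
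Adding the two terms proves the claim. ∎

The lemma allows all bins to share their primes. Even if one prime divides every entry of $x$, the later stages correct for it in expectation.

### 3.3 The Full Sketch

We now prove Theorem 9. Let $k$ be the smallest power of four with $k\ge C/\varepsilon^2$, for a sufficiently large constant $C$.

**One scale.** For a scale $R$, take an 8-wise independent hash function $h:[n]\to[R]$ and keep its first $B=\min\{R,k\}$ bins. The load $X_c$ is the number of non-zero entries of $x$ in $h^{-1}(c)$. Let $t_0\ge1$ be the smallest power of two with $t_0^3\ge k/B$. As $A_j(c)$ we use a load counter of capacity $2^jt_0$ on the entries in bin $c$. The estimate of this scale is
$$\hat N_R=(R/B)\,Y.$$

**Error.** Assume $N\le R$. By 8-wise independence, the first eight factorial moments of $X_c$ are at most 1. Hence $\mathbb EX_c^8$ is at most the eighth moment of $\mathrm{Pois}(1)$, which is a constant. Given $h$, Lemma 10 lets us apply Lemma 12 with $e_c=X_c^8/t_0^3$. Thus
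$$\mathbb E\Big(\hat N_R-\frac RB\sum_cX_c\Big)^2=O\Big(\frac{R^2}{B^2}\cdot\frac B{t_0^3}\Big)=O\Big(\frac{R^2}k\Big).$$
If $B=R$, then $\frac RB\sum_cX_c$ equals $N$. Otherwise it has mean $N$ and variance at most $NR/k$. In both cases,
$$\mathbb E(\hat N_R-N)^2=O(R^2/k).\tag{3}$$

**Space of one scale.** Stage $j$ involves $B4^{-j}$ bins, and each pick takes $2j$ bits. The counters and picks together take
$$O\Big(\sum_{j\ge0}B4^{-j}\cdot2^jt_0\,(j+\log t_0+\beta)\Big)=O(Bt_0^2\beta)=O(k^{2/3}B^{1/3}\beta)\tag{4}$$
bits.

**The case $\varepsilon^2n\ge1$.** We maintain all scales and, independently, the sketch of Lemma 11. If it reports "zero", we return 0. If it reports $R$, we return $\hat N_R$. When $N\le R\le2^{15}N$, Chebyshev's inequality and (3) show that the error exceeds $\varepsilon N$ with probability $O(1/(\varepsilon^2k))$. This is at most $1/8$ for large $C$, so the total failure probability is below $1/3$.

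For the scales $R\le k$, the bounds (4) form a geometric series with sum $O(k\beta)$. There are $O(\log(2\varepsilon^2n))$ larger scales, and each takes $O(k\beta)$ bits.

The error analysis concerns one scale at a time, so the scales can share randomness. We obtain every $h$ by truncating a single 8-wise independent function. All load counters of equal capacity in the scales share their hash functions and primes. As there are $O(\log k)$ capacities, this takes $O(\log k\,(\log n+\log k+\beta))$ bits. Since $\log n\le\log(2\varepsilon^2n)+\log k$, these bits and the rough estimate both fit within the claimed bound.

**The case $\varepsilon^2n<1$.** Let $z=k/n\ge1$. We keep only the scales $R\le n/z^2$. By (4), they take $O(k^{2/3}(n/z^2)^{1/3}\beta)=O(n\beta)$ bits in total. The hash functions and the rough estimate also fit in $O(n\beta)$ bits.

One additional structure replaces the larger scales. It gives each coordinate its own bin, with empty bins added to reach a power of four. For stage $j$, choose a prime $p_j$ uniformly from the first $r_j$ primes, where $r_j$ is the smallest power of two with $r_j\ge z^38^jb$. Let $A_j(c)$ indicate whether $x_c\not\equiv0\pmod{p_j}$. The space is
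$$O\Big(\sum_{j\ge0}n4^{-j}(j+\log z+\beta)\Big)=O\big(n(\log z+\beta)\big).$$

Lemma 12 applies with $e_c=z^{-3}$ for non-zero entries and $e_c=0$ otherwise. It gives $\mathbb E(Y-N)^2\le19N/z^3$. We return this $Y$ when the rough estimate exceeds $n/z^2$. If that estimate is correct, then $N>2^{-15}n/z^2=2^{-15}k/z^3$. The mean squared error is then $O(N^2/k)$, and Chebyshev's inequality finishes the proof as before. ∎

**Comparison to the previous sketch.** For $m,M\le n^{O(1)}$, $\varepsilon=n^{-1/4}$ and constant $\delta$, the space drops from $O(\sqrt n\log^2n)$ to $O(\sqrt n\log n\log\log n)$. For $\varepsilon=n^{-1/2}$ it is $O(n\log\log n)$, below the $\Theta(n\log n)$ bits needed to store $x$. The sketch of [12] has constant update time, whereas one copy of ours changes $O(\log(1/\varepsilon))$ residues per update in expectation.

## 4 Conclusion

We have determined the space needed to count distinct elements with deletions, up to constant factors, in the ranges of Theorems 1 and 2. For $\varepsilon\ge n^{-1/2}$, higher accuracy requires more bins but no more bits per bin on average. In the range of Theorem 1, independent repetition is an optimal way to reduce the failure probability, and restricting to strict streams saves only a constant factor.

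**Future work.** Our bounds need not match when $\log(1/\delta)$ is unbounded and close to or above $\varepsilon^2n$, when $m$ is nearly linear in $n$, or when $M$ is far larger than any polynomial in $m$. We do not know whether Theorem 4 holds for strict streams. It also remains open to combine optimal space with constant update time. We have not tried to optimise constants.

## A Proof of Lemma 8

We extract fair coin flips from the summands, a classical device in local limit theory [13].

At least $K/2$ of the variables have entropy at least $\frac12\log L$. A variable on $[L]$ with an atom of mass above $3/4$ has entropy below $1+\frac14\log L\le\frac12\log L$. So each of these $K/2$ variables has two values of probability at least $1/(4L)$ each. By the pigeonhole principle, at least $K/(2L)$ of them have the same gap $g\in[L-1]$ between their two values.

Generate each of these variables as a mixture. With probability $1/(2L)$, flip a fair coin between its two values. Otherwise, draw from the remaining distribution. The number $F$ of coin flips is binomial with mean at least $K/(4L^2)=2500Q^2$. By Chebyshev's inequality, $F\ge1250Q^2$ except with probability at most $4/(2500Q^2)<0.001$.

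Condition on everything except the outcomes of the coins. The sum is then a constant plus $g\cdot\mathrm{Bin}(F,\frac12)$. By unimodality, the total variation distance between $\mathrm{Bin}(F,\frac12)$ and its shift by one equals its largest point probability, which is at most $1/\sqrt F$. As $g$ divides $Q=L!$, shifting the sum by $Q$ amounts to $Q/g$ such shifts. Altogether, the distance is at most $0.001+1/\sqrt{1250}<0.03$. ∎

## B Proof of Lemma 11

Let $a=\lceil\log n\rceil$ and take a pairwise independent function $h_0:[n]\to\{0,\dots,2^a-1\}$. For $0\le i\le a$, *sample $i$* consists of the coordinates whose hash value is divisible by $2^i$. For each sample we keep a load counter of capacity $2^{28}$. These counters share their hash functions, so the space is $O(\beta\log n)$.

We report "zero" if all counters return 0, which is always the case for $N=0$. Otherwise, let $i^*$ be the largest index with a positive counter. We return the smallest scale $R\ge\min\{n,128\cdot2^{i^*}\}$.

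Let $N>0$. The samples are nested, so by Markov's inequality $2^{i^*}>64N$ has probability at most $1/64$.

Let $i_0$ be the largest index with $N/2^{i_0}\ge64$, or $0$ if there is none. The number $X$ of non-zero entries in sample $i_0$ has mean below 128. Each of the following events has probability at most $1/64$:

- $X=0$, by Chebyshev's inequality (for $i_0=0$ it is impossible);
- $X>2^{13}$, by Markov's inequality;
- $X\le2^{13}$ and the counter is wrong, by Lemma 10.

With probability at least $15/16$, we therefore have $N/128<2^{i_0}\le2^{i^*}\le64N$. This gives $N\le R\le2^{15}N$. ∎
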